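# Seifert's conjecture for nondegenerate brake orbits, and a concave disk without orthogonal geodesic chords

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Hamiltonian of classical type on ℝ²ⁿ with nondegenerate brake orbits has at least n of them in any compact regular potential well. There are infinitely many unless the well has the mod 2 homology of a point. We assume no convexity in the position variables, no spatial symmetry and no index condition. We also construct a Riemannian disk with strongly concave boundary and no orthogonal geodesic chord. It refutes the theorem on which an announced proof of Seifert's conjecture rests.

## 1. Introduction

A smooth function H(q,p) on ℝ²ⁿ is of *classical type* if it is even in p and H_pp is positive definite. Natural Hamiltonians ½Σaⁱʲ(q)pᵢpⱼ+V(q) are examples. Every positively curved convex hypersurface invariant under p↦−p is a level set of such a function.

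Put V=H(·,0) and normalize the energy to 0. We assume throughout that 0 is a regular value, that {H≤0} is compact, and that the *well* Ω={V≤0} is nonempty and connected.

A *brake orbit* is a periodic orbit in {H=0} that meets {p=0}. We count brake orbits by their images. A brake orbit is *nondegenerate* if no eigenvalue of its linearized Poincaré map is a root of unity.

In 1948 Seifert [Se] found one brake orbit for natural Hamiltonians when Ω is a disk, and conjectured that there are at least n. Nonresonant harmonic oscillators have exactly n.

### Previous results

- Existence of one orbit was extended by Bolotin [Bol] and Weinstein [W].
- The bound n is known under pinching-type conditions [GZ, Sz] and near radial potentials [GGP3].
- Liu and Zhang [LZ1] proved the bound n for convex, centrally symmetric energy surfaces, without nondegeneracy.
- For n=2 and dynamically convex surfaces, there are two or infinitely many brake orbits [FK].
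- The bound n is stated in [KKK] for nondegenerate, real dynamically convex surfaces. Liu and Xie [LX, §1.2] show that the argument has a gap, because time reversal fixes the even iterates. They recover the result under central symmetry.

Giambò, Giannoni and Piccione approached the conjecture through orthogonal geodesic chords in Riemannian disks with strongly concave boundary. They assert the existence of one such chord in [GGP1] and of two in [GGP2]. In [GGP4, Theorem 3.6] they assert n under a technical condition, and deduce Seifert's conjecture. Theorem B below contradicts these three statements about chords.

### New results

A brake orbit x has two turning points. Starting a full oscillation at either of them gives two critical points of the action functional of §2. Let b(x)≥0 be the absolute difference of their Morse indices.

**Theorem A.** *Let H be of classical type. Suppose that it has only finitely many brake orbits x₁,…,x_r, all nondegenerate. Then:*

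1. *Ω has the mod 2 homology of a point;*
2. *r = n + b(x₁)+⋯+b(x_r);*
3. *the actions of x₁,…,x_r are pairwise incommensurable.*

**Corollary.** *Suppose that all brake orbits are nondegenerate. Then there are at least n of them, whatever the topology of Ω. There are infinitely many if Ω has nonzero reduced mod 2 homology. If H is also even in q, there are exactly n or infinitely many.*

In particular, Seifert's conjecture holds for nondegenerate systems in every dimension. So does its version for convex hypersurfaces without central symmetry.

**Theorem B.** *There is a smooth Riemannian 2-disk with strongly concave boundary in which no nonconstant geodesic meets the boundary orthogonally at both ends. It also satisfies the technical condition of [GGP4]: some interior point lies on no geodesic that is tangent to the boundary at one end and tangent or orthogonal to it at the other.*

Theorem B does not disprove Seifert's conjecture. I do not prove the degenerate case of the conjecture, which in view of Theorem B should be regarded as open.

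### Method

We study the cohomology R(t) of the path space relative to the sublevel t of the action, and show that dim R(t)=1 for all t>0. Combining a Smith inequality with bounded lifetimes of classes goes back to Shelukhin [Sh]. Çineli, Ginzburg and Gürel [CGG] added index recurrence and proved the analogous one-dimensionality for closed orbits of dynamically convex Reeb flows.

Here convexity is replaced by a new argument. Multiplication by a suitable class, in a product of Goresky–Hingston type [GH], is bijective at high action. Smith theory carries this bijectivity down to action near zero, where R(t) is known. A Borsuk–Ulam argument then controls the iterates fixed by time reversal.

In §§2–6 we assume the hypotheses of Theorem A. Homology and cohomology have coefficients in an algebraic closure 𝔽 of 𝔽₂.

## 2. The action functional

Change H away from {H≤0}, keeping it positive there and of classical type, so that H=h₂(q)|p|²+h₀(q) for large |p| and H=|p|²+1 for large |q|. To do this, take a regularized maximum with a steep quadratic function of p, and then interpolate in q.

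Let L be the Legendre transform of H and put K=L+V. There are constants c,C>0 with

$$c|v|^2\le K\le C|v|^2,\qquad v\cdot K_v\ge c|v|^2,\qquad |K_q|\le C|v|^2. \tag{1}$$

Let P=[0,∞)×ℝⁿ×L²([0,1],ℝⁿ). An element (τ,q,w) with τ>0 represents the path γ:[0,τ]→ℝⁿ with mean value q and velocity γ̇(τs)=w(s)/√τ. Elements with τ=0 are regarded as located at q. The action

$$S(\gamma)=\int_0^\tau L(\gamma,\dot\gamma)\,dt$$

is C¹ on P°={τ>0}. It extends continuously to τ=0, with value ‖w‖²/(4h₂(q)). Put

$$A_t=\{S<t\},\qquad Y_t=(P,A_t),\qquad R(t)=H^*(Y_t),\qquad f(t)=\dim R(t).$$

Increasing τ slightly on compact sets shows that A_t∩P°⊂A_t is a weak equivalence.

For 0≤s₁≤s₂≤1, let γ[s₁,s₂] be the restriction of γ to [s₁τ,s₂τ]. Its w-component is √(s₂−s₁)·w(s₁+(s₂−s₁)·). It depends continuously on (γ,s₁,s₂), the action is additive under cutting, and S(γ[s,s])=0.

The group G=ℤ/2 acts linearly on P by time reversal γ↦γ̄, preserving S. Taking the first half of a path identifies the fixed pair Y_{2t}^G with Y_t.

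The critical points of S are the *chords*: solutions of energy 0 with zero momentum at both ends. Each brake orbit has exactly two turning points z≠z′. Let Z be the set of all 2r turning points. The chords are the paths zᵏ, for z∈Z and k≥1, that start at z and make k half oscillations. We have S(zᵏ)=kℓ_z, where ℓ_z=ℓ_{z′}>0. Fix ℓ_*>0 with ℓ_*≤ℓ_z for all z.

Give P° the complete G-invariant Finsler norm

$$|\delta\tau|/\tau+(|\delta q|+\|\delta w\|)/(1+\tau).$$

The next lemma is a version of the contact-type compactness argument of [Co].

**Lemma 1.** *A sequence with S bounded and ‖dS‖→0 has a subsequence that either converges to a chord, or satisfies τ→0 and S→0.*

*Proof.* Put p(t)=∫₀ᵗL_q and y=L_v−p. Testing dS on variations that vanish at time τ gives ‖y‖₂≤‖dS‖(1+√τ)/(1+τ). Hence μ=|y|+|y|² satisfies ∫μ→0. Moreover

$$\dot\gamma=H_p(\gamma,p+y),\qquad \dot p=-H_q(\gamma,p+y),\qquad p(0)=0 .$$

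The function E=H(γ,p) therefore satisfies |Ė|≤C(1+|p|²)μ≤C′(E+C′)μ. So p is bounded and the oscillation of E tends to 0. If τ→0, it follows that S→0.

Suppose that τ is bounded away from 0. Uniform rescaling of time is a variation of bounded norm, since ‖w‖²≤C(1+τ). The derivative of S along it is −∫H(γ,L_v). Hence E→0 uniformly.

For a small fixed λ>0,

$$L-\lambda\frac{d}{dt}\big(p\cdot\nabla V(\gamma)\big)\ge c|p|^2+\lambda|\nabla V(\gamma)|^2-o(1)-C\mu .$$

The sum of the first two terms on the right is bounded away from 0 near {H=0}. Integrating bounds τ. A subsequence of (γ,p) then converges uniformly after rescaling time, and the equation for γ̇ gives convergence in P°. ∎

### Morse theory

We show in §3 that each chord γ has nondegenerate Hessian. Write i(γ) for its index.

Although S need not be C², the usual reduction to broken extremals applies near γ. If τ and sufficiently many equally spaced nodes are fixed, S is locally uniformly convex in the remaining variables. Minimizing over them gives a smooth Morse function of the same index.

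A *negative disk* at γ is a small smooth i(γ)-parameter family of piecewise smooth paths, centered at γ, on which the Hessian is negative definite. It can be chosen to consist of smooth paths. The maximal negative subspaces form a convex set of graphs over a fixed one. So all negative disks define the same class in H_*(P,A_{S(γ)}). Let

$$\lambda_\gamma:R(S(\gamma))\to\mathbb F$$

be evaluation on this class.

By Lemma 1, the Palais–Smale condition holds at nonzero levels. Standard Morse theory [Ch] gives two facts.

- The inclusion A_t⊂A_{t′} is a weak equivalence if [t,t′) contains neither 0 nor a critical value.
- If c is critical, the negative disks at level c form a basis of H_*(A_{c+},A_c). Here c+ means a number slightly larger than c.

**Lemma 2.** *There is C₀>0 such that R(t+C₀)→R(t) is zero for every real t. In particular, R(t)=0 for t<0.*

*Proof.* Fix q₀∉Ω. Choose v₀>0 so that L(q,v)<0 when |v|=v₀ and q is outside a large ball. Every straight run at speed v₀ then has action less than some constant C₀.

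Take a compact family in A_t∩P°. Gradually append to each path the straight run from its endpoint to q₀. Then append a rest at q₀ whose duration grows to T; this lowers the action by TV(q₀). If T is large, we can now erase each path from its beginning until only the rest remains, keeping the action below t.

So the family contracts in A_{t+C₀}. Since P is contractible, the lemma follows. ∎

**Lemma 3.** *R(t) is naturally a graded H\*(Ω)-module. For 0<t≤ℓ_\*, there is a module isomorphism R^{\*+1}(t)≅H\*(Ω,∂Ω).*

*Proof.* Let O⊂P be the open set of paths not contained in Ω, and put A′_t=A_t∪O. Given a compact family in A′_t, insert a rest of duration λ·max(V,0) at each of many equally spaced nodes of each path. This does not increase S, and for large λ it moves the family into A_t. So A_t⊂A′_t is a weak equivalence.

Let U be an open neighborhood of Ω that deformation retracts to Ω, and let P_U be the set of paths in U. Excision gives

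$$R(t)=H^*(P_U,A'_t\cap P_U).$$

Evaluation at any point of the path defines the module structure. All these evaluation maps are homotopic.

Put N_σ={τ<σ}. For σ and ε small, ‖w‖ is bounded on A_ε∩N_σ. We have |γ−q|≤√τ‖w‖ and ∫(γ−q)=0. So by (1), the derivative of S in the radial direction of w is at least

$$c\|w\|^2-C\sqrt\tau\|w\|^3-C\tau^2\|w\|^2\ge0 .$$

Thus the pair Q_σ=(A_ε∩N_σ, A_{−ε}∩N_σ) deformation retracts to its constant paths, on which S=−τV(q). For ε≪σ, projection to q identifies its homology with that of (ℝⁿ,ℝⁿ∖Ω). The same holds for Q_{σ/e}.

By Lemma 1, ‖dS‖ is bounded away from 0 on {|S|≤ℓ_*/2, τ≥σ/e}. Run a descending pseudo-gradient flow of speed at most 1 for unit time, cut off near τ=0. It changes τ by a factor of at most e. For small ε it sends A_ε into A_{−ε}∪N_σ, and it keeps N_{σ/e} inside N_σ.

By excision, H_*(Q_σ)→H_*(A_ε,A_{−ε}) is onto. Also, a class of Q_{σ/e} that vanishes in (A_ε,A_{−ε}) already vanishes in Q_σ. So the map is an isomorphism.

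Shrinking the duration of constant paths to 0 now shows that the inclusion of points (ℝⁿ,ℝⁿ∖Ω)→(A′_ε,O) is a cohomology isomorphism. It is H\*(Ω)-linear, and O=A′_{−ε} is acyclic by Lemma 2. The exact sequence of the triple (P,A′_ε,O) finishes the proof. ∎

It follows that f(t)<∞ for t>0. Lemmas 2 and 3 also show that Z is nonempty.

Write H\*_G for Borel cohomology, so that H\*_G(point)=𝔽[u]. We use the localization theorem [AP]: for a finite-dimensional G-CW pair, restriction to the fixed pair becomes an isomorphism after inverting u.

**Lemma 4.** *For t>0, localization holds for Y_t and for its product with any finite G-CW pair. Consequently f(2t)≥f(t).*

*Proof.* Decreasing t slightly, we may assume that it is regular. Both A_{−2} and its fixed set are acyclic, so it suffices to treat (A_t,A_{−2}).

By Lemma 1, ‖dS‖ is bounded away from 0 where −2≤S≤t and τ is large. Hence an equivariant pseudo-gradient flow of bounded speed sends A_t into A_{−2}∪N_σ in bounded time, for some large σ.

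On A_t∩N_σ the norm ‖w‖ is bounded. Deform w linearly to its averages over N equal subintervals. This deformation is equivariant and moves paths uniformly by O(N^{−1/2}). By (1) and convexity in v, it increases S by at most O(N^{−1/2}).

For large N, the inclusion of (A_t∩N_σ, A_{−2}∩N_σ) in (A_{t+},A_{−1}) therefore factors, up to G-homotopy, through a finite-dimensional pair. Together with excision, this exhibits the restriction homomorphism of (A_t,A_{−2}) as a retract of that of a finite-dimensional pair. The same argument applies to the products.

Finally, H\*_G(Y_{2t}) has rank f(t) over 𝔽[u] by localization. The Gysin sequence shows that it is generated by at most f(2t) elements. ∎

## 3. Indices of iterates

The next lemma uses Bott's method [Bot]. Part (d) is an index recurrence statement in the spirit of [LoZ, LZ2].

**Lemma 5.** *Every chord has nondegenerate Hessian. For each brake orbit there are Δ_z=Δ_{z′}≥1 and a finite set Θ_z=Θ_{z′} of irrational numbers with the following properties.*

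*(a) kΔ_z+1 ≤ i(zᵏ) ≤ kΔ_z+n.*

*(b) i(z^{k+l}) ≤ i(zᵏ)+i(zˡ)−1 when k is even.*

*(c) The difference i(zᵏ)−i(z′ᵏ) is the same for all even k.*

*(d) Given l₀, there is η>0 with the following property. If k>l₀ is even and dist(kϑ,ℤ)<η for all ϑ∈Θ_z, then kΔ_z is within 1/4 of an integer d, and*

$$i(z^{k-l})\le d\qquad(1\le l\le l_0).$$

*Proof.* Let γ=zᵏ, let T be the half period, and let Q be the fixed-time second variation with free ends. Vary γ by ξ and extend its time interval by σ. Since γ̇ and L_v vanish at the endpoint, the Hessian of S is

$$Q(\xi)-2\sigma\,\nabla V\cdot\xi(kT).$$

Consider the vector (ξ,σ)=(0,1) and the k vectors obtained by restricting γ̇ to one half oscillation and extending by 0. They span an isotropic subspace. Indeed, γ̇ is a Jacobi field that vanishes at the times jT, where its linearized momentum is −∇V. For the same reason, pairing with these k+1 vectors spans the k+1 independent functionals ∇V·ξ(jT), 0≤j≤k.

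Call ξ *admissible* if it is tangent to ∂Ω at all times jT. Let ι(k) be the index of Q on admissible fields. Splitting off k+1 hyperbolic planes gives

$$i(z^k)=k+1+\iota(k). \tag{2}$$

A null field of Q on the admissible space is a Jacobi field on each half oscillation. It is tangent to the energy level, and its momentum jumps by multiples of ∇V. Hence it defines a continuous solution of the linearized flow modulo the Hamiltonian vector field. That solution is zero exactly when the field is a piecewise multiple of γ̇. By reflection, a nonzero solution would give a k-th root of unity as an eigenvalue of the Poincaré map. So the Hessian of S is nondegenerate.

Continuity of an admissible field at a turning time is a condition of codimension n−1. Dropping it proves (b). It also gives

$$j\,\iota(k)-(j-1)(n-1)\le\iota(jk)\le j\,\iota(k). \tag{3}$$

For |ω|=1, let Λ(ω) be the index of Q over one period on complex admissible fields with ξ(t+2T)=ωξ(t). The description of null fields shows that Λ is locally constant off the spectrum of the Poincaré map. Also Λ(ω̄)=Λ(ω).

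Write the unit eigenvalues as e^{±2πiϑ}, with ϑ∈Θ_z⊂(0,½). There are integers s_ϑ such that

$$I(k):=\sum_{\omega^k=1}\Lambda(\omega)=k\Lambda(-1)+\sum_\vartheta s_\vartheta\,(2\lfloor k\vartheta\rfloor+1). \tag{4}$$

Fields on [0,kT] correspond to even 2kT-periodic fields. Decompose these over the k-th roots of unity. Reflection interchanges the summands for ω and ω̄. Let a_±≤Λ(±1) be the index on the even part of the summand for ±1. Then

$$\iota(k)=\tfrac12I(k)+c(k),$$

where c(k)=a₊−½Λ(1) for odd k, and c(k)=a₊+a₋−½Λ(1)−½Λ(−1) for even k. In particular c(k)≤½I(k).

The function Λ is the same for z and z′, which proves (c). The limit of ι(k)/k exists; call it Δ_z−1. Then (2) and (3) give (a).

For (d), let m_ϑ be the integer nearest to kϑ, and put d′=½kΛ(−1)+Σs_ϑm_ϑ and d=k+d′. For small η, d is within 1/4 of kΔ_z. Also, (4) gives I(k−l)=2d′−I(l) for 1≤l≤l₀. Hence

$$\iota(k-l)=d'-\tfrac12I(l)+c(l)\le d'.$$

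By (2), i(z^{k−l})≤d−l+1≤d. ∎

## 4. The product and descent

For t,a>0, the cutting map (γ,s)↦(γ[0,s],γ[s,1]) is a map of pairs

$$Y_{t+a}\times([0,1],\{0,1\})\longrightarrow Y_t\times Y_a .$$

Pulling back cross products defines a product R(t)⊗R(a)→R(t+a) of degree −1. It commutes with the restriction maps in t and a. Time reversal reverses the order of the factors. The product is H\*(Ω)-linear in each factor, because cutting also respects the pairs used in Lemma 3.

**Lemma 6.** *Let γ₁=zᵏ with k even, γ₂=zˡ and γ=z^{k+l}. If i(γ)=i(γ₁)+i(γ₂)−1, then*

$$\lambda_\gamma(\alpha\beta)=\lambda_{\gamma_1}(\alpha)\,\lambda_{\gamma_2}(\beta)$$

*for all α∈R(S(γ₁)) and β∈R(S(γ₂)).*

*Proof.* Put cⱼ=S(γⱼ). Let D(x) be a negative disk of smooth paths at γ, and let F(x,s) be the result of cutting D(x) at s. Let s₀ satisfy F(0,s₀)=(γ₁,γ₂).

Away from (0,s₀), the map F takes values in (A_{c₁}×P)∪(P×A_{c₂}). For x≠0 this holds because the total action is less than c₁+c₂. For x=0 it holds because S(γ[0,s]) is strictly increasing. So λ_γ(αβ) is the value of α×β on the restriction of F to a small ball about (0,s₀).

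Let S̃ be the sum of the actions on P×P, and B its Hessian at (γ₁,γ₂). Since B is nondegenerate and ∂_sF≠0, there is a smooth vector ζ with B(∂_sF,ζ)<0. Put σ=s−s₀ and F_μ=F+μσζ. We have S̃(F(x,s))=S(D(x)). On a fixed small ball and for small μ≥0, Taylor's formula therefore gives

$$\tilde S\circ F_\mu-c_1-c_2\le-c|x|^2-c\mu\sigma^2+C\mu|x||\sigma| .$$

So F_μ is a homotopy of maps of pairs. For small μ>0 it is a negative disk for S̃ of dimension i(γ)+1=i(γ₁)+i(γ₂). It thus represents the same class as the product of negative disks at γ₁ and γ₂. ∎

Fix t>0. Call a>0 *good* if, for some θ∈R(t), left multiplication by θ is a bijection R(a)→R(a+t). The class θ need not be homogeneous.

Bijectivity is the nonvanishing of a determinant that is polynomial in θ. So it holds on a Zariski open set of θ. It also suffices to find θ with coefficients in an extension field of 𝔽.

**Lemma 7 (descent).** *If 2a and 2a+t are good, then a is good.*

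*Proof.* Choose θ that works for both. Let 𝒯={0≤s₁≤s₂≤1}, with the involution (s₁,s₂)↦(1−s₂,1−s₁). Put X=Y_{2a+2t}×(𝒯,∂𝒯) and define

$$\kappa:X\to Y_t\times Y_t\times Y_{2a},\qquad
\kappa(\gamma,s_1,s_2)=\big(\gamma[0,s_1],\ \overline{\gamma[s_2,1]},\ \gamma[s_1,s_2]\big).$$

Let G act on the target by exchanging the first two factors and reversing the third. Then κ is equivariant. On fixed pairs it is the cutting map that defines R(t)⊗R(a)→R(a+t).

The map ψ(ω)=κ\*(θ×θ×ω) is ω↦(θω)θ̄, up to a shift of degree by 2. Time reversal conjugates right multiplication by θ̄ to left multiplication by θ. So ψ is bijective.

The invariant class θ×θ lifts to a class Θ∈H\*_G(Y_t×Y_t). Indeed, for a homogeneous basis (eᵢ) of R(t), the classes eᵢ×eᵢ lift by Steenrod's external square, and the classes eᵢ×eⱼ+eⱼ×eᵢ lift by transfer. Define the 𝔽[u]-linear map

$$\Psi:H^*_G(Y_{2a})\to H^*_G(X),\qquad \Psi(\omega)=\kappa^*(\Theta\times\omega).$$

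Filter EG by the spheres Sᵏ. Over each pair (Sᵏ,Sᵏ⁻¹), the same formula gives the bijection ψ. By the five lemma it gives a bijection over each Sᵏ. Passing to the inverse limit, Ψ is bijective on u-adic completions.

Now invert u and apply Lemma 4. We obtain a bijection

$$R(a)\otimes\mathbb F((u))\longrightarrow R(a+t)\otimes\mathbb F((u)).$$

By the description of κ on fixed pairs, this is left multiplication by the restriction of Θ to the diagonal, which lies in R(t)⊗𝔽[u]. So a is good. ∎

## 5. The spaces R(t) are one-dimensional

A *cluster of precision η* is a family k=(k_z) of positive even integers, with k_z=k_{z′}, such that:

- the *levels* c_z=k_zℓ_z differ pairwise by less than η;
- dist(k_zϑ,ℤ)<η for all z∈Z and ϑ∈Θ_z.

Its *start* is min c_z. A sum of clusters is a cluster, and the precisions add.

The linear flow s↦(s/(2ℓ_z), sϑ/ℓ_z)_{z,ϑ} on a torus returns to each neighborhood of 0 with bounded gaps. So for each η, every sufficiently long positive interval contains the start of a cluster of precision η.

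Consider a cluster with sufficiently small precision η₀ and sufficiently large start t. Let d_z be the integer nearest to k_zΔ_z. Call the numbers d_z+1 the *special degrees*. By Lemma 5(a), i(z^{k_z})≥d_z+1. Call z *low* if equality holds.

With ρ_z=Δ_z/ℓ_z we have d_z=ρ_zt+O(1). If ρ_z=ρ_y, then d_z=d_y. Otherwise |d_z−d_y| exceeds any prescribed constant, because t is large.

**Lemma 8.** *R(t) is concentrated in the special degrees, and f(t)≤2r.*

*Proof.* Suppose Rᵖ(t)≠0. By Lemma 2, both maps R(t+C₀)→R(t)→R(t−C₀) vanish. Morse theory then gives a chord of index p with action in [t,t+C₀), and a chord of index p−1 with action in [t−C₀,t).

The first is z^{k_z+j}, with j≥0 bounded. The second is y^{k_y−l}, with l≥1 bounded. By Lemma 5(a), d_z−d_y is bounded, so d_z=d_y. Lemma 5(a) gives p≥d_z+1, and Lemma 5(d) gives p−1≤d_y. So p is special.

Among the chords with action in [t,t+C₀), none has index one less than a special degree. Those whose index is special are exactly the z^{k_z} with z low. Both facts follow from Lemma 5(a), Δ_z≥1 and the separation of the special degrees. The second fact gives f(t)≤2r. ∎

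These two facts also describe a filtration of R(t). For t≤c≤t+C₀, let F(c) be the image of R(c) in R(t). By the first fact, F(c) is isomorphic to the part of R(c) in special degrees.

For low z, the negative disk at z^{k_z} therefore defines a functional λ_z on F(c_z). Put λ_z=0 for the other z. Partition Z into *blocks* B of equal level c_B. The functionals λ_z, z∈B, identify

$$F(c_B)/F(c_B+)\cong W_B\subset\mathbb F^B ,$$

and these are all the graded pieces of the filtration.

The *type* of the cluster is its partition together with the subspaces W_B. These subspaces are defined over 𝔽₂, so there are finitely many types.

**Proposition 9.** *Ω has the mod 2 homology of a point, and f(t)=1 for all t>0. Let p(t) be the degree of R(t). There are t,ε>0 such that [t,t+ε) contains exactly one multiple of each ℓ_z, this multiple is even, and*

$$p(t+\varepsilon)=p(t)+n .$$

*Proof.* **Step 1: choosing two clusters.** For any s>0, f is constant on some interval (s−δ,s]. By Lemma 4, f≥f(s) on (2ʲ(s−δ),2ʲs]. Given a precision, this interval contains [t,t+ℓ_*] for some cluster start t once j is large.

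By Lemma 8, f is therefore bounded. Let m be its maximum. There is a sequence of clusters whose precisions tend to 0, whose starts t tend to infinity, and for which f=m on [t,t+ℓ_*]. Passing to a subsequence, assume that they all have the same type.

Fix one of them, k, of precision η₀/2, with levels c_z and large start a. Choose J such that ε=a/2ᴶ<ℓ_*/2.

Now choose a later cluster k′, with levels c′_z and start t. We require its precision η′ to be so small that 2ᴶη′ is less than ε, η₀/2 and every gap between distinct levels of k. The word "good" will refer to this t.

**Step 2: a+jt is good for 0≤j<2ᴶ.** For 1≤j≤2ᴶ, the family k+jk′ is a cluster of precision η₀. Its start is at least a+jt, and there is no critical value from a+jt up to, but excluding, that start. So the description above applies to R(a+jt).

If z is low for k and k′, it is low for each k+jk′, by Lemma 5(a,b). Thus Lemma 6 applies to the corresponding concatenations.

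In each block B, choose a subset B′ such that W_B projects isomorphically onto 𝔽^{B′}. Its elements are low for both clusters. Choose a basis (ω_z) of R(a), indexed by the union of the sets B′, such that

$$\omega_z\in F(c_B),\qquad\lambda_y(\omega_z)=\delta_{yz}\qquad(y,z\in B').$$

Extend the functionals λ_y of the cluster k+jk′ arbitrarily to R(a+jt). For θ∈R(t), consider the square matrix

$$M_{yz}(\theta)=\lambda_y(\theta^j\omega_z),$$

where θʲ means j successive left multiplications.

If c_y<c_z, then c_z+jt>c_y+jc′_y. Since θʲω_z comes from R(c_z+jt), we get M_{yz}=0. So M is block triangular.

Fix a block B. The two clusters have the same type, so there is θ∈F(c′_B)⊂R(t) with λ_y(θ)=1 for all y∈B′. For this θ, Lemma 6 shows that the diagonal block belonging to B is the identity.

Thus every diagonal block has a nonzero polynomial as its determinant, and so does M. For generic θ, all the maps θʲ:R(a)→R(a+jt), 1≤j≤2ᴶ, are therefore injective. They are bijective because f(a)=m is maximal. Hence θ:R(a+jt)→R(a+(j+1)t) is bijective for 0≤j<2ᴶ.

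**Step 3: descending to small action.** By Lemma 7, a/2+jt is good for 0≤j<2^{J−1}. After J such steps, ε is good. So for some θ, multiplication

$$\theta:R(\varepsilon)\longrightarrow R(t+\varepsilon) \tag{5}$$

is bijective. By Lemma 3, m=dim H\*(Ω,∂Ω).

Let α∈Hʲ(Ω) with 0<j≤n. Distinct special degrees differ by more than n, so αθ=0. For every β∈R(ε) we then have θ(αβ)=(αθ)β=0, and hence αβ=0. Lemma 3 and Lefschetz duality give α=0.

So Ω is acyclic and m=1. Lemmas 3 and 4 give f≥1, so f≡1.

Finally, R(ε) has degree n+1 and the product has degree −1. So (5) gives p(t+ε)=p(t)+n. The only multiple of ℓ_z in [t,t+ε) is k′_zℓ_z. ∎

## 6. Proof of Theorem A

Part 1 is contained in Proposition 9.

Let c be a critical value. The exact sequence

$$R^*(c)\to H^*(A_{c+},A_c)\to R^{*+1}(c+)$$

shows that there are at most two chords at level c. Each brake orbit that occurs at this level contributes two, zᵏ and z′ᵏ. So only one orbit occurs at each level, which proves part 3.

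The same sequence shows that the two indices are p(c) and p(c+)−1. Call a chord *essential* if its negative disk is nonzero in H_*(Y_c). At least one of the two chords is essential, and an essential chord has index p(c).

Let x be the orbit in question. We claim that

$$p(c+)-p(c)=1-b(x)\qquad\text{when $k$ is even.} \tag{6}$$

By Lemma 5(c), the two indices differ by b(x), so the claim is clear if b(x)=0. Suppose b(x)>0, and let z be the turning point whose even iterates have the larger index. It suffices to show that zᵏ is essential for every k.

For odd k, time reversal exchanges zᵏ and z′ᵏ, so both are essential. Suppose now that zᵏ is essential, with action c. We show that z²ᵏ is essential.

Choose a G-invariant negative disk D at z²ᵏ, using maximal negative subspaces of the even and odd variations. Its fixed set is a negative disk at zᵏ. By localization, the restriction map

$$H^*_G(Y_{2c})\longrightarrow H^*_G(D,\partial D)$$

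is therefore nonzero.

Since f(2c)=1, the source is generated over 𝔽[u] by one element of degree p(2c). The target vanishes in degrees below i(z²ᵏ). Hence i(z²ᵏ)≤p(2c).

The chord z′²ᵏ has strictly smaller index, so it is not essential. Thus z²ᵏ is essential. Induction on the power of 2 dividing k proves (6).

Summing (6) over the critical values in the interval [t,t+ε) of Proposition 9 gives

$$n=\sum_{j=1}^r\big(1-b(x_j)\big).$$

This is part 2. ∎

*Proof of the Corollary.* Only the last assertion needs an argument. Suppose H is even in q and there are finitely many brake orbits. By part 3, the antipodal map preserves each of them. It fixes no turning point, since ∇V(0)=0. So it exchanges the two turning points of each orbit, and every b(xⱼ) is zero. ∎

## 7. Proof of Theorem B

We start with a planar domain without double normals, of the kind found by Bos [Bos]. We then make its boundary concave by changing the metric in a thin collar. The point to check is that the collar cannot guide geodesics along the boundary.

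### The planar domain

Take an equilateral triangle of side 1. In polar coordinates (r,φ) at each vertex, apply the twist (r,φ)↦(r,φ+g(r)). For a small η>0 and a suitable r₁>0, choose g smooth with:

- g=2π for r≤r₁, and g=0 for r≥1/100;
- 0≤−rg′≤η everywhere;
- −rg′ positive and nondecreasing on (r₁,1/200].

The tangent direction of a twisted side is g+arctan(rg′) plus a constant. So the sides have nonzero curvature for r₁<r≤1/200.

Round each corner symmetrically inside r<r₁/10 by a smooth convex arc, called a *tip*. Let D be the resulting closed disk. The remaining boundary points are *arm points* if they are within 2/5 of a vertex, and *middle points* otherwise. For small η, the following three statements hold.

**(i)** *The inward normal ray from an arm point leaves D at its first boundary contact, at an angle close to 30°.* On the scale of the distance to the vertex, the two sides are C¹-close to a straight 60° wedge, for which this is elementary.

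**(ii)** *No segment in D joins the region r≤r₁ at a vertex to the region r≥1/200.* Its polar angle would change by at least 2π−π/3−O(η), which exceeds π.

**(iii)** *Before it leaves D, an inward normal ray can be tangent to ∂D only at points of nonzero curvature.* For arm points this follows from (i). A ray from a tip stays in r<1/200 by (ii), and it has no tangency in the convex set D∩{r≤r₁}. A ray from a middle point cannot reach r≤r₁. It is parallel to an altitude, whereas in the region r≥1/200 the boundary is nearly parallel to the sides of the triangle.

No segment in D is normal to ∂D at both ends. By (i), neither end can be an arm point. If one end is in a tip, then by (ii) so is the other, and in the same tip; but the normal turns by only 120° along a tip. Finally, two middle points never have opposite normals.

### The metric

Let d be the signed distance to ∂D, positive inside. Choose a smooth nondecreasing function χ with χ(s)=s near 0, constant on (−∞,−1] and on [1,∞). Let C exceed the maximal absolute curvature of ∂D. Put

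$$u_\varepsilon=C\varepsilon\,\chi(d/\varepsilon),\qquad g_\varepsilon=e^{2u_\varepsilon}|dx|^2 .$$

In Euclidean arclength, a g_ε-geodesic satisfies ẍ=∇u_ε−⟨∇u_ε,ẋ⟩ẋ. So its Euclidean curvature is bounded independently of ε, and it is straight outside the collar |d|<ε. Near ∂D it satisfies

$$\ddot d=\operatorname{Hess}d\,(\dot x,\dot x)+C\chi'(d/\varepsilon)\,(1-\dot d^{\,2}). \tag{7}$$

When d=ḋ=0, the right side is positive. This is strong concavity of the boundary.

Suppose that for a sequence ε→0 there are geodesics x_ε in D that are orthogonal to ∂D at both ends. Interior contacts with ∂D are allowed. By the curvature bound, a subsequence converges locally in C¹ to a curve x in D of positive, possibly infinite, length. This curve starts along an inward normal ray, and it is straight while it is in the interior of D.

Suppose that x follows this ray up to a boundary contact that is not its endpoint. The contact is tangential. By (iii), the boundary has nonzero curvature there, so it is strictly concave there and Hess d(ẋ,ẋ)>0.

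Since χ′≥0, equation (7) gives d̈≥c>0 along x_ε on a fixed interval around the contact time, for all small ε. So d∘x is strictly convex on this interval, and the contact is isolated. As x is C¹, it continues along the same line.

Thus x is a straight segment. It has finite length and is normal to ∂D at both ends, which is impossible. This proves the first assertion of Theorem B for small ε.

For the second assertion, choose x₀ within 1/10 of the center of the triangle and at distance more than 1/25 from each altitude. A line through x₀ meets at most one of the balls of radius 1/50 about the vertices.

If it meets none, it leaves D transversally at both ends. If it meets one, then in the other direction it leaves D through the opposite side, at an angle bounded away from both 0° and 90°. These properties persist for g_ε when ε is small. So no geodesic in D through x₀ is tangent to the boundary at one end and tangent or orthogonal to it at the other. ∎
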